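\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\begin{document}

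\title[Normalization of deformation rings]
{On the normalization of potentially Barsotti--Tate deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a two-dimensional potentially Barsotti--Tate deformation ring
of tame type, over any $p$-adic field, becomes normal and Cohen--Macaulay
once the traces of Frobenius are adjoined to it.
It follows that the $p$-power torsion kernel in Kisin's $R=\mathbb{T}$ theorem
for Hilbert modular forms of weight two is zero,
however $p$ ramifies in the totally real field.
\end{abstract}

\maketitle

\section*{Introduction}
Let $p$ be any prime, $K$ a finite extension of $\Q_p$, and
$\bar\rho:G_K\to GL_2(\F)$ a continuous representation over a finite field
of characteristic $p$. For a tame inertial type $\tau$, let $R^\tau$ be the
reduced, $p$-torsion free framed deformation ring whose points in
characteristic zero are the potentially crystalline lifts $\rho$ of type $\tau$
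with Hodge--Tate weights $\{0,1\}$ at every embedding. We assume $R^\tau\neq0$.
The ring $R^\tau[1/p]$ is regular by \cite[Theorem 3.3.8]{Ki2}.
The singularities of $R^\tau$ itself are much less understood. For this reason
the patching argument of \cite{Ki3} identifies a global deformation ring with
a Hecke ring only modulo $p$-power torsion.

Let $w$ be a lift of the geometric Frobenius to the Weil group. The trace of
$w$ on the Weil--Deligne representation of $\rho^\vee$ is the value at $\rho$
of an element $T_w\in R^\tau[1/p]$. We write $\tilde R^\tau$ for the
$R^\tau$-subalgebra of $R^\tau[1/p]$ generated by all the $T_w$, and call
$\rho$ ordinary if some $T_w(\rho)$ is a unit.
Our main result is as follows.

\begin{thmn}
The ring $\tilde R^\tau$ is the normalization of $R^\tau$.
It is Cohen--Macaulay, and its special fiber is reduced.
The non-ordinary points of $\Spec R^\tau[1/p]$, if there are any, form one
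connected component.
If $\tau$ is cuspidal, then $R^\tau$ itself is a normal Cohen--Macaulay domain.
\end{thmn}

When $K$ is unramified, and $p\geq7$ or $K=\Q_5$, Le~Hung, M\'ezard and Morra
\cite{LMM} proved that the normalization of $R^\tau$ has rational singularities
and is even Gorenstein, and they determined when $R^\tau$ is normal.
Their results show that $R^\tau$ can fail to be Cohen--Macaulay already for
$K=\Q_p$, so the $T_w$ cannot be left out.
When $K$ is arbitrary and $\bar\rho$ is trivial, Snowden \cite{Sno} proved
normality and the Cohen--Macaulay property for suitably modified ordinary rings,
and raised the problem of the non-ordinary case.
For $K=\Q_p$ there are results in higher weight in \cite{HP} and \cite{Bao};
the latter also studies the ring obtained by adjoining the trace of Frobenius.
The assertion on connected components is due to Kisin \cite{Ki3},
Gee \cite{Gee} and Imai \cite{Ima} for trivial $\tau$ and odd $p$.
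For non-scalar $\tau$ and unramified $K$, the components were studied in
\cite{CDM} and \cite{LMM}.

The Cohen--Macaulay property has the following global consequence, which is
stated precisely in Theorem \ref{global}.

\begin{thmn}
For every totally real field $F$ and every odd $p$, the map
$\tilde R^{\sigma,\psi}_{F,S}\to\mathbb{T}^\square$ of
\cite[Theorem 3.4.11]{Ki3} is an isomorphism.
\end{thmn}

As in \cite{Sno} and \cite{LMM}, we study the coherent cohomology of a
resolution of $\Spec R^\tau$. For ramified $K$, the fibers of Kisin's
resolution can have arbitrarily large dimension. We do not describe them.
Instead we reach every lattice by a sequence of elementary modifications,
that is, we work on a tower of $\mathbb{P}^1$-bundles, and we apply there the
Koszul complex method of Kempf, Lascoux and Weyman \cite[Chapter 5]{Wey},
which Snowden used on $\mathbb{P}^1$.
In a suitable sense each degree of cohomology on the tower uses up two units
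of weight, and the equations for $\varphi$-stability have weight two.
This gives the vanishing of higher cohomology.
The classes on the borderline are accounted for by the powers of the
traces of Frobenius.

\subsection*{Notation}
The residue field $k$ of $K$ has $q=p^f$ elements, and $e$ is the ramification
index of $K$. We fix a uniformizer $\pi$, with Eisenstein polynomial
$E(v)\in W(k)[v]$. We put $N=q^2-1$, fix an $N$-th root $\pi'$ of $\pi$, and put
$K'=K(\mu_N,\pi')$ and $\Gamma=\Gal(K'/K)$. The residue field of $K'$ is $k'$.
Our coefficient ring $\cO$ is the ring of integers of a finite extension of
$\Q_p$ containing all conjugates of $K'$. Its uniformizer is $\varpi$ and its
residue field is $\F$. The cyclotomic character has Hodge--Tate weight $1$.
A non-scalar tame type is a principal series type if its two characters extend
to $G_K$, and is cuspidal otherwise. The index $i$ always runs over $\Z/f\Z$.

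\section{Preliminaries}
We begin with Kisin's resolution in the presence of tame descent data.
The first two lemmas are essentially known, see \cite{Ki3}, \cite{CL} and
\cite{CEGS}. We derive them in the form that we need.

Choose compatible $p^n$-th roots $\pi'_n$ of $\pi'$, and put
$K'_\infty=\bigcup_nK'(\pi'_n)$ and $K_\infty=\bigcup_nK((\pi'_n)^N)$.
Then $\Gal(K'_\infty/K_\infty)=\Gamma$.
For an $\cO$-algebra $B$ we write
$(W(k)\otimes_{\Z_p}B)[[u]]=\prod_iB[[u]]$, numbered so that the Frobenius sends
the factor $i-1$ to the factor $i$ by the $B$-linear map $\varphi:u\mapsto u^p$.
We put $v=u^N$ and let $E_i(v)\in\cO[v]$ be the components of $E(v)$.
We grade $B((u))$ by $\Z/N\Z$, with $u$ in degree $1$.
The functor $\varphi^*$ multiplies degrees by $p$.

Let $\Lambda$ be a local $\cO$-algebra of finite cardinality.
By Fontaine's theory, applied to $V^\vee=\Hom_\Lambda(V,\Lambda)$,
representations $V$ of $G_{K_\infty}$ on finite free $\Lambda$-modules correspond
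to \'etale $\varphi$-modules $M=M(V)$. These are families of free
$\Lambda((v))$-modules $M_i$ with isomorphisms
$\Phi_i:\varphi^*M_{i-1}\to M_i$. Put $M[u]=M\otimes_{\Lambda((v))}\Lambda((u))$.
The $\varphi$-module of $V|_{G_{K'_\infty}}$ is $W(k')\otimes_{W(k)}M[u]$.
Its $\Gamma$-stable lattices correspond to the graded lattices of $M[u]$,
an inertia element $g$ acting in degree $d$ by $(g(\pi')/\pi')^d$.

Suppose that $V$ has rank two, and let $B$ be a $\Lambda$-algebra.
A graded lattice of type $\{d,d'\}$ in $M_i\otimes B((u))$ is a graded projective
$B[[u]]$-lattice which, locally on $B$, has a homogeneous basis of degrees $d,d'$.
The condition that inertia acts modulo $u$ through $\tau^\vee$ prescribes
a type $\{d_i,d'_i\}$ for each $i$, and
$\{pd_{i-1},pd'_{i-1}\}\equiv\{d_i,d'_i\}\bmod N$.
We choose integer representatives with
\[
 d_i-N<d'_i\leq d_i,\qquad pd_{i-1}\equiv d_i\quad(1\leq i\leq f-1),
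\]
and put $c_i=d_i+d'_i$. The type $\tau$ is scalar if and only if $d_i=d'_i$.
We have $pd_{f-1}\equiv d_0$ unless $\tau$ is cuspidal, in which case
$pd_{f-1}\equiv d'_0$.

Let $\sK(M)(B)$ be the set of families $\fM=(\fM_i)$ of graded lattices of types
$\{d_i,d'_i\}$ such that
\[
 \Phi_i(\varphi^*\fM_{i-1})\subset\fM_i,\qquad
 (\ext2\Phi_i)(\ext2\varphi^*\fM_{i-1})=E_i(v)\ext2\fM_i .
\]
We call such an $\fM$ a Kisin module. We attach to it the $B[[v]]$-modules
\[
 \fh_i=\Hom(\varphi^*\fM_{i-1},\fM_i)_0,\qquad \fe_i=\End(\fM_i)_0
\]
of maps of degree zero. The $\Phi_i$ induce a $B$-linear endomorphism
$\varphi^f$ of $\fM_0/u\fM_0$. If $\tau$ is scalar, let $T$ be its trace.
If $\tau$ is a principal series type, let $\alpha$ and $\beta$ be the scalars by
which it acts in degrees $d_0$ and $d'_0$. If $\tau$ is cuspidal, it exchanges
these two degrees. By the \emph{Frobenius functions} we mean $T$ in the first
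case, $\alpha$ and $\beta$ in the second, and the empty set in the third.

Call a finite $G_{K'}$-module flat if it is the generic fiber of a finite flat
group scheme of $p$-power order over $\cO_{K'}$. A $\varphi$-stable lattice has
height $\leq1$ if $E(v)$ kills the cokernel of $\Phi$.
We use the following results.
\begin{enumerate}
\item[(A)] Restriction to $G_{K'_\infty}$ is fully faithful on flat modules.
The restriction of $V$ to $G_{K'_\infty}$ extends to a flat module if and only if
its $\varphi$-module is generated by a finite $W(k')[[u]]$-submodule of height
$\leq1$. See \cite[Theorem 3.4.3]{Bre} and \cite[\S2.3]{Ki1}, and
\cite[\S4]{Kim} for all $p$.
\item[(B)] The projective lattices of height $\leq1$ are represented by a
projective $\Lambda$-scheme. For a representation over a complete Noetherian
local ring $R$ with finite residue field, these schemes algebraize to a
projective $R$-scheme, whose structure map becomes a closed immersion after
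inverting $p$. See \cite[\S1]{Ki2}.
\item[(C)] A $p$-adic lattice representation of $G_{K'}$ has flat finite quotients
if and only if it is crystalline with Hodge--Tate weights in $\{0,1\}$.
It then has a unique lattice $\fM$ of height $\leq1$. The module
$(\fM/u\fM)[1/p]$ is the contravariant $D_{\mathrm{cris}}$, compatibly with
$\varphi$ and with descent data, and the cokernel of $\Phi$ gives the
Hodge--Tate weights. See \cite{Ki1} and \cite[\S2.5]{Ki2}.
\end{enumerate}

The functor $\sK(M)$ is a closed subscheme of the scheme in (B).
Let $R^{\mathrm{fl}}$ be the ring classifying the lifts of $\bar\rho$ that are flat
on $G_{K'}$. Let $\sG$ be the projective $R^{\mathrm{fl}}$-scheme whose base change
to each Artinian quotient is the corresponding $\sK(M)$, and put
$\sC=\sG\otimes_\cO\F$. By formal GAGA, the universal modules $\fM_i/u^n\fM_i$
and their Frobenius maps are defined on $\sG$. In particular the Frobenius
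functions lie in $H^0(\sG,\cO_\sG)$.

\begin{lem}\label{universal}
Let $\rho:G_{K_\infty}\to GL_2(\Lambda)$ lift $\bar\rho|_{G_{K_\infty}}$, let $M$
be its $\varphi$-module, and let $\Lambda_0$ be the image of $\Lambda$ in
$H^0(\sK(M),\cO_{\sK(M)})$. Then $\rho\otimes\Lambda_0$ extends uniquely to a lift
of $\bar\rho$ that is flat on $G_{K'}$. Hence
$\sK(M)=\sG\otimes_{R^{\mathrm{fl}}}\Lambda_0$, and there is a morphism
$\sK(M)\to\sG$, functorial in $(\Lambda,\rho)$.
\end{lem}

\begin{proof}
The finite ring $\Lambda_0$ embeds in a finite product $B$ of Artinian quotients
of local rings of $\sK(M)$ at closed points. The intersection of
$M[u]\otimes\Lambda_0$ with the tautological lattice over $B$ has height $\leq1$.
So by (A) the action of $G_{K'_\infty}$ on $\Lambda_0^2$ extends to a flat action
of $G_{K'}$. By full faithfulness this extension is unique, $\Lambda_0$-linear,
and compatible with conjugation by $G_{K_\infty}$. Since
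$G_K=G_{K'}G_{K_\infty}$ and $G_{K'}\cap G_{K_\infty}=G_{K'_\infty}$, the two
actions glue. The result lifts $\bar\rho$ by uniqueness, because
$\bar\rho|_{G_{K'}}$ is flat.
\end{proof}

Put $\epsilon=0$ if $\tau$ is scalar, and $\epsilon=1$ otherwise.
In homogeneous bases, an element of $\fh_i$ is given by four elements
$a_1,\dots,a_4$ of $B[[v]]$, and its determinant is
$a_1a_4-v^\epsilon a_2a_3$. Let $\mathbf{M}_i\subset\mathbb{A}^{4e}_\cO$ be the
scheme of quadruples in $B[v]/E_i(v)$ with $a_1a_4=v^\epsilon a_2a_3$, and put
$\mathbf{M}=\prod_i\mathbf{M}_i$.

\begin{lem}\label{local}
\begin{enumerate}
\item The $ef$ equations of $\mathbf{M}\otimes\F$ define a reduced complete
intersection.
\item The scheme $\sG$ is flat over $\cO$, and $\sC$ is a reduced local complete
intersection.
\item The scheme $\sG$ lies over $R^\tau$, and $\sG[1/p]=\Spec R^\tau[1/p]$.
The ring $\tilde R^\tau$ is the $R^\tau$-subalgebra of $H^0(\sG,\cO_\sG)$
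generated by the Frobenius functions.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $Z_e=\mathbf{M}_i\otimes\F$, and let $Z_0$ be a point.
All components of $Z_e$ have dimension at least $3e$.
If $\epsilon=1$, the locus where $a_1$ or $a_4$ is a unit is smooth of dimension
$3e$, and its complement is $Z_{e-1}\times\mathbb{A}^2$.
If $\epsilon=0$, the locus where some $a_j$ is a unit is smooth of dimension $3e$,
and its complement is $Z_{e-2}\times\mathbb{A}^4$, or a point if $e=1$.
By induction the complement has dimension less than $3e$. So $Z_e$ is a
generically smooth complete intersection, hence reduced.
It follows also that $\mathbf{M}$ is $\cO$-flat.

(2) By Lemma \ref{universal}, the completed local ring of $\sG$ at a closed point
classifies the deformations of the Kisin module $\fM$ together with a basis of its
Galois representation lifting the given one. Adding homogeneous bases of
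$\fM_i/E_i$ and of $\varphi^*\fM_{i-1}/E_i$ gives a power series ring over it.
The matrices of the $\Phi_i$ define a map from the resulting functor to
$\mathbf{M}$, and this map is formally smooth. Indeed, given a lift of the
matrices modulo $E_i$, we lift the free graded modules, the bases, and then the
matrices compatibly. The new determinants are divisible by $E_i$, and the
quotients are units because they lift units. Now (2) follows from (1), as every
point of $\sG$ specializes to a closed point.

(3) By (2), $\sG$ is reduced. By (B) and (C), $\sG[1/p]$ is a closed subscheme of
$\Spec R^{\mathrm{fl}}[1/p]$ with the same closed points as $\Spec R^\tau[1/p]$.
This gives the first assertion. The element $w$ acts on $D_{\mathrm{cris}}$ as
the product of $\varphi^f$ and the image of $w$ in $\Gamma$. So by (C), $T_w$ is
$\zeta T$, $\zeta\alpha+\zeta'\beta$ or $0$ in the three cases, where $\zeta$ and
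$\zeta'$ are $N$-th roots of unity. In the second case $\zeta/\zeta'$ takes at least
two values modulo $\varpi$ as $w$ varies. This gives the second assertion.
\end{proof}

The scheme $\sC$ is projective over a power series ring over $\F$, and such a
ring has a finite $p$-basis. So the cotangent complex of $\sC$ over $\F$ is
perfect, and its determinant $\omega_\sC$ is a dualizing sheaf.

\begin{lem}\label{dualizing}
We have $\omega_\sC\cong\bigotimes_i\det(\fh_i/\fe_i\Phi_i)^{-1}$.
\end{lem}

\begin{proof}
We use the straightening argument of \cite[\S2]{PR2}.
Put $n=e+1$. Fix free graded $\F[[u]]$-modules $\fM_i^\circ$ of types
$\{d_i,d'_i\}$, and form $\fh=\bigoplus\fh_i$ and $\fe=\bigoplus\fe_i$ for them.
Let $H=(\fe/v^n)^\times$, a smooth connected group, and let $\sC'\to\sC$ be the
$H$-torsor of graded isomorphisms $\fM_i^\circ/v^n\cong\fM_i/v^n$.

Consider the points $A=(A_i)$ of $\fh$ such that each $\det A_i$ is $v^e$ times a
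unit. Then $v^e\fh\subset\fe A\subset\fh$. Let $P_0\subset\fh/v^n$ be the scheme of
such $A$ modulo $v^n$, and let $P$ be the scheme of the cosets
$(1+v^n\fe)A=A+v^n\fe A$. Thus $P\to P_0$ is a torsor under the vector bundle
$v^n\fh/v^n\fe A\cong\fh/\fe A$.
For $g'\in1+v^n\fe$, the map $g\mapsto g'A\varphi(g)A^{-1}$ is a contraction of
$1+v^n\fe$, since $pn-e>n$. So there is a unique $g\in1+v^n\fe$ with
$gA\varphi(g)^{-1}=g'A$. This means that Kisin modules with a basis modulo $v^n$
have no automorphisms and are classified by $P$.

We obtain an $H$-equivariant morphism $\sC'\to P$.
By Lemma \ref{universal}, on completed local rings at closed points of the closed
fiber it is a torsor under the formal group of $GL_2$, which acts by changing the
basis of the Galois representation. This action commutes with $H$. Hence the
cotangent complex of $\sC'\to P$ is an equivariantly trivial bundle of rank four.

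By Lemma \ref{local}, $P_0$ is open in a complete intersection in $\fh/v^n$, whose
equations take values in the representation
$\bigoplus_i\Hom(\ext2\varphi^*\fM^\circ_{i-1},\ext2\fM^\circ_i)_0/v^e$ of $H$.
So $\omega_\sC$ differs from the asserted bundle only by the determinants of
this representation, of $\fh/v^n$, and of the Lie algebra of $H$.
Let $\chi_i$ be the determinant on the $i$-th factor of the diagonal torus of $H$.
On this torus the three characters are $\prod_i(\chi_i/\chi_{i-1})^e$,
$\prod_i(\chi_i/\chi_{i-1})^{2n}$ and $1$. Hence all three are trivial.
\end{proof}

\begin{lem}\label{determinant}
Let $\Lambda$ be a non-zero Artinian quotient of $R^\tau/\varpi$, with
$\varphi$-module $M$. There are bases $x_i,y_i$ of $M_i$ with the following
properties.
\begin{enumerate}
\item If $A_i$ is the matrix of $\Phi_i$, then
$u^{pc_{i-1}-c_i}\det A_i\in v^e\Lambda[[v]]^\times$.
\item Every $B$-valued point $\fM$ of $\sK(M)$ satisfies
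$\ext2\fM_i=u^{c_i}B[[u]]\,x_i\wedge y_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $\F$, the determinant of any closed point of $\sK(M)$ shows that (1) can be
arranged. The universal determinant over $R^\tau$ is constant on inertia.
So $\ext2M$ is obtained from $\ext2(M\otimes\F)\otimes_\F\Lambda$ by multiplying
the Frobenius maps by units of $\Lambda$, and (1) can be arranged over $\Lambda$.

For (2), write locally $\ext2\fM_i=g_iu^{c_i}B[[u]]\,x_i\wedge y_i$ with
$g_i\in B((u))^\times$. Then $\varphi(g_{i-1})/g_i\in B[[u]]^\times$.
So the least exponent of $u$ occurring in $g_i$ is $p$ times that for $g_{i-1}$,
and all these exponents are zero. The same holds for the $g_i^{-1}$.
Hence $g_i\in B[[u]]^\times$.
\end{proof}

\section{Main theorem}
Until the end of the proof of Lemma \ref{transfer}, all schemes are over $\F$.
A family of lattices is called constant if it comes from $\F$.

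Fix an $\F[[v]]$-lattice $L_0\subset\F((v))^2$. For $r\geq0$, let $X_r$ be the
scheme of chains of lattices
\[
 L_0\subset L_1\subset\dots\subset L_r
\]
such that each $\ell_t=L_t/L_{t-1}$ is a line bundle killed by $v$.
Let $\ell_0$ be the trivial line bundle, and put
\[
 V_t=L_t/vL_t,\qquad\Theta_t=(\ell_1\otimes\dots\otimes\ell_t)^{-1},\qquad
 \ell_J=\bigotimes_{t\in J}\ell_t\quad(J\subset\{1,\dots,r\}).
\]
The lattice $\ext2L_t$ is constant. So $V_t$ has trivial determinant, and there is
an exact sequence $0\to\ell_t^{-1}\to V_t\to\ell_t\to0$.
The map $X_r\to X_{r-1}$ is the $\mathbb{P}^1$-bundle of lines in
$v^{-1}L_{r-1}/L_{r-1}\cong V_{r-1}$, and $\ell_r$ is its tautological subbundle.

Put $X=\prod_iX_r$. We mark objects pulled back from the $i$-th factor by a first
subscript $i$. We say that a vector bundle on $X$ has \emph{weight $\leq w$} if it
is a successive extension of line bundles $\bigotimes\ell_{i,t}^{m_{i,t}}$ with
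$\sum|m_{i,t}|\leq w$. We use the same term on $X_r$.
Weights are preserved by duals and add under tensor products.
The $b$-th exterior, symmetric and divided powers multiply them by $b$.

\begin{lem}\label{vanishing}
\begin{enumerate}
\item Let $\mathcal{E}$ have weight $\leq w$, and let $\mathcal{L}$ be a product of
non-negative powers of the $\Theta_{i,t}$. Then
$H^j(X,\mathcal{E}\otimes\mathcal{L})=0$ for $2j>w$. The same holds on $X_r$.
\item We have $H^j(X_r,\ell_r^a\otimes\ell_J)=0$ for $j>|a|$ and every $J$.
\end{enumerate}
\end{lem}

\begin{proof}
The derived direct image of $\ell_r^m$ on $X_{r-1}$ is $\Sym^{-m}V_{r-1}$ in
degree $0$ if $m\leq0$. It is zero if $m=1$, and it is $(\Sym^{m-2}V_{r-1})^\vee$
in degree $1$ if $m\geq2$. These bundles are filtered by powers
$\ell_{r-1}^{m'}$, with $|m'|\leq|m|$ in the first case and $|m'|\leq m-2$ in the
last. So induction on $r$ and the K\"unneth formula give (1) for trivial
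$\mathcal{L}$.

In (2), the total exponent $m$ of $\ell_r$ is $a$ or $a+1$. If $m\leq0$, then
$|m'|\leq|a|$. If $m\geq2$, then $|m'|\leq|a|-1$. So (2) also follows by
induction on $r$.

The bundle $\Sigma=L_{i,t}/L_0$ has weight $\leq1$ and is a subbundle of the
trivial bundle $W=v^{-r}L_0/L_0$. If $g$ is the rank of $W/\Sigma$, then
$\Theta_{i,t}=\ext g(W/\Sigma)$ has the finite resolution
\[
 \dots\to D^2\Sigma\otimes\ext{g-2}W\to\Sigma\otimes\ext{g-1}W\to\ext gW
 \to\Theta_{i,t}\to0,
\]
where $D^n$ is the divided power. Suppose that (1) holds for $\mathcal{L}$ and that
$2j>w$. Then $H^{j+n}(X,\mathcal{E}\otimes D^n\Sigma\otimes\mathcal{L})=0$ for all
$n\geq0$. Hence (1) holds for $\mathcal{L}\otimes\Theta_{i,t}$.
\end{proof}

For an integer $m\geq0$ put $\bar L_t=L_t/v^mL_0$. This bundle is filtered by trivial
bundles and by $\ell_1,\dots,\ell_t$, each occurring once. So its exterior powers
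are filtered by the $\ell_J$ with $J\subset\{1,\dots,t\}$, and
Lemma \ref{vanishing}\,(2) gives
\begin{equation}\label{small}
 H^j(X_r,\ell_r^a\otimes\ext b\bar L_t)=0\quad\text{for }j>|a|,\ b\geq0,\ t\leq r.
\end{equation}

\begin{lem}\label{border}
Let $r,b\geq1$.
\begin{enumerate}
\item The groups $H^b(X_r,\ell_r^b\otimes\ext b\bar L_{r-1})$ and
$H^b(X_r,\ell_r^{-b}\otimes\ext b\bar L_r)$ vanish.
\item The groups $H^b(X_r,\Sym^bV_r\otimes\ext b\bar L_r)$ and
$H^b(X_r,\ell_r^b\otimes\ext b\bar L_r)$ have dimension at most one, and vanish
for $b>r$.
\item The group $H^b(X_r,\ell_r^{-b}\otimes\ext b\bar L_{r-1})$ has dimension at
most one, and vanishes for $b>r-1$.
\end{enumerate}
\end{lem}

\begin{proof}
The first group in (1) is zero if $b=1$. Otherwise it is
\[
 H^{b-1}\bigl(X_{r-1},(\Sym^{b-2}V_{r-1})^\vee\otimes\ext b\bar L_{r-1}\bigr),
\]
which vanishes by \eqref{small}. For the second group put
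$L^+=v^{-1}L_{r-1}/v^mL_0\cong L_{r-1}/v^{m+1}L_0$. Since
$L^+/\bar L_r\cong\ell_r^{-1}$, we have an exact sequence
\[
 0\to\ell_r^{1-b}\otimes\ext{b+1}\bar L_r\to\ell_r^{1-b}\otimes\ext{b+1}L^+
 \to\ell_r^{-b}\otimes\ext b\bar L_r\to0.
\]
By \eqref{small}, the first two terms have no cohomology in degrees $\geq b$.
This proves (1).

Next consider
\[
 0\to\ell_r^{-b}\otimes\ext b\bar L_{r-1}\to\ell_r^{-b}\otimes\ext b\bar L_r
 \to\ell_r^{1-b}\otimes\ext{b-1}\bar L_{r-1}\to0.
\]
By (1), the group in (3) for $b$ is a quotient of the same group for $b-1$,
which is $\F$ when $b=1$. The group in (3) also equals
$H^b(X_{r-1},\Sym^bV_{r-1}\otimes\ext b\bar L_{r-1})$, and $\dim X_{r-1}=r-1$.
This proves (3) and, after replacing $r$ by $r+1$, the assertion on the first
group in (2). The second group in (2) is a quotient of the first, by
\eqref{small} applied to the kernel of $\Sym^bV_r\to\ell_r^b$.
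\end{proof}

From now on $r\geq2$ is even and $L_0=v^{r/2}\F[[v]]^2$. Let $x,y$ be the standard
basis of $\F((v))^2$. Let $\mathrm{Fl}_i$ be the ind-scheme of graded lattices in
$\F((u))^2$ of type $\{d_i,d'_i\}$ whose determinant is generated by
$u^{c_i}x\wedge y$. It is the affine Grassmannian of $SL_2$ over $\F((v))$ if
$\tau$ is scalar, and the affine flag variety otherwise.
Writing $L[u]$ for the extension of scalars of $L$ from $\F[[v]]$ to $\F[[u]]$,
we map $X$ to $\prod_i\mathrm{Fl}_i$ by
\[
 \fM_i=u^{d_i}L_{i,r}[u]+u^{d'_i}L_{i,r-1}[u].
\]
This is the Demazure resolution of a product $\bar X$ of Schubert varieties.
We use the following result of \cite{Fal}; see also \cite[\S\S6, 8, 9]{PR1}.
\begin{enumerate}
\item[(D)] The derived direct image of $\cO_X$ is $\cO_{\bar X}$. The ind-scheme
$\prod_i\mathrm{Fl}_i$ is reduced, so it is the union of the schemes $\bar X$ as
$r$ grows.
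\end{enumerate}
If $\tau$ is scalar, then $\fM_i/u\fM_i=V_{i,r}$. Otherwise $\fM_i/u\fM_i$ is the sum
of $\ell_{i,r}$ in degree $d_i$ and $\ell_{i,r}^{-1}$ in degree $d'_i$.

On $\bar X$ and $X$, the modules $\fh_i$ and $\fe_i$ are families of lattices in
$M_2(\F((v)))$. For a family of lattices $\mathfrak{P}$ we put
$\lambda(\mathfrak{P})=\det(\mathfrak{P}/\fN)$, where $\fN$ is any constant
sublattice. We define a line bundle on $\bar X$ by
\[
 \Omega=\bigotimes_i\lambda(\fe_i)\otimes\lambda(\fh_i)^{-1},
\]
and use the same letter for its pullbacks.

\begin{lem}\label{positive}
On $X$, the bundle $\Omega$ is a product of non-negative powers of the
$\Theta_{i,t}$.
\end{lem}

\begin{proof}
For a family $\fM$ of graded lattices of type $\{d,d'\}$, let $\mu(\fM)$ be the
product of the bundles $\lambda$ of its parts of degrees $d$ and $d'$.
Let $\fM'$ and $\fM$ be families of the same type, with constant determinants,
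on the two factors of $X_r\times X_r$. Then
\[
 \lambda(\Hom(\fM',\fM)_0)\cong\mu(\fM')\otimes\mu(\fM).
\]
Indeed, since $X_r$ is a tower of $\mathbb{P}^1$-bundles, we may check this with one
of the two lattices fixed. In that case $\Hom(\fM',\fM)_0$, which is the part of
degree $d+d'$ of $\fM'\otimes\fM$, is the sum of the parts of degrees $d$ and $d'$
of the other lattice. It follows that
$\Omega\cong\bigotimes_i\mu(\fM_i)\otimes\mu(\varphi^*\fM_i)^{-1}$.

We compute one factor and omit $i$. If $\tau$ is scalar, it is $\Theta_r^{2p-2}$.
Otherwise $\mu(\fM)=\Theta_r^{-1}\otimes\Theta_{r-1}^{-1}$.
Put $\gamma=\lfloor p(d-d')/N\rfloor$, so that $0\leq\gamma\leq p-1$.
The parts of $\varphi^*\fM$ of degrees $pd$ and $pd'$ are homothetic to
$\varphi^*L_r+v^{-j}\varphi^*L_{r-1}$ for $j=\gamma$ and $j=\gamma+1$.
For $0\leq j\leq p$, the bundle $\lambda$ of this lattice is
$\Theta_r^{-p}\otimes\ell_r^{-j}=\Theta_r^{j-p}\otimes\Theta_{r-1}^{-j}$.
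So the factor is $\Theta_r^{2(p-1-\gamma)}\otimes\Theta_{r-1}^{2\gamma}$.
\end{proof}

Take $n$ so large that
\[
 v^nM_2(\F[[v]])\subset v^{e+1}\fh_i\subset\fh_i\subset v^{-n}M_2(\F[[v]])
\]
on $\bar X$ for all $i$. Put
$U=\bigoplus_iv^{-n}M_2(\F[[v]])/v^nM_2(\F[[v]])$, and let
\[
 \sA\subset X\times U
\]
be the total space of the subbundle defined by the $\fh_i$.
Thus $\sA$ consists of the pairs of a point of $X$ and a family of truncated
matrices $(A_i)$ with $A_i\varphi^*\fM_{i-1}\subset\fM_i$. No condition is imposed
on the determinants. The Frobenius functions are defined on $\sA$.
The rings $\F[U]$ and $H^0(\sA,\cO_\sA)$ are graded by the degrees in the $A_i$,
and the Frobenius functions have degree $(1,\dots,1)$.

Let $\fX_i$ be the annihilator of $\fh_i$ for the pairing given by the constant
term of the trace. The linear equations of $\sA$ form the bundle
$\xi=\bigoplus_i\xi_i$, where $\xi_i=\fX_i/\fN_i$ and
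$\fN_i=v^{n+1}M_2(\F[[v]])$. Since the determinants of our lattices are constant,
constant isomorphisms of the ambient spaces give
\begin{equation}\label{tensor}
 \fh_i\cong(\varphi^*\fM_{i-1}\otimes\fM_i)_{c_i},\qquad
 \fX_i\cong(\varphi^*\fM_{i-1}\otimes\fM_i)_{c_i-1}.
\end{equation}
Here the outer subscripts denote graded parts.

\begin{lem}\label{two}
For large $n$, the bundle $\xi_i$ has weight $\leq2$.
For large $m$, so does $\fN_i/v^m\fX_i$.
\end{lem}

\begin{proof}
We ascend from the constant lattice $\fM_i^c=u^{d_i}L_0[u]$ to $\fM_i$ through the
graded lattices
\begin{align*}
 &u^{d_i}L_{i,t-1}[u]+u^{d_i+j}L_{i,t}[u]&&(1\leq t\leq r,\ N\geq j\geq0),\\
 &u^{d_i}L_{i,r}[u]+u^jL_{i,r-1}[u]&&(d_i\geq j\geq d'_i).
\end{align*}
The successive quotients are killed by $u$ and are of the form
$\ell_{i,t}^{\pm1}$. After refinement, the same is true of the pullback of this
chain by $\varphi$. Hence the two quotients in
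\[
 \varphi^*\fM^c_{i-1}\otimes\fM^c_i\subset\varphi^*\fM^c_{i-1}\otimes\fM_i
 \subset\varphi^*\fM_{i-1}\otimes\fM_i
\]
have graded filtrations with pieces $\F^2\otimes\ell_{i,t}^{\pm1}$ and
$\ell_{i-1,t}^{\pm1}\otimes\fM_i/u\fM_i$ respectively.
By \eqref{tensor}, the quotients of $\fX_i$ and $\fh_i$ by all small constant
lattices therefore have weight $\leq2$. Finally,
$\fN_i/v^m\fX_i\cong v^{-m}\fN_i/\fX_i$ is dual to such a quotient of $\fh_i$.
\end{proof}

We fix $n$ as in this lemma. For bundles $\mathcal{E}_i$ on $X$ and
$\bb=(b_i)\in\Z_{\geq0}^f$, put $|\bb|=\sum b_i$ and
\[
 h(\mathcal{E};\bb)=\dim H^{|\bb|}\Bigl(X,\bigotimes_i\ext{b_i}\mathcal{E}_i\Bigr).
\]
Suppose that $\mathcal{E}_i\to\mathcal{E}'_i$ are surjections whose kernels and
targets have weight $\leq2$. The kernel of the induced map on
$\bigotimes_i\ext{b_i}$ has weight $\leq2|\bb|$, so Lemma \ref{vanishing} gives
\begin{equation}\label{quotient}
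 h(\mathcal{E}';\bb)\leq h(\mathcal{E};\bb).
\end{equation}

\begin{lem}\label{bound}
Suppose that $\bb\neq0$ and $h(\xi;\bb)\neq0$. Then $\tau$ is not cuspidal, and
$\bb=(b,\dots,b)$ with $b\leq r$. Moreover $h(\xi;\bb)\leq2$, and
$h(\xi;\bb)\leq1$ if $\tau$ is scalar or $b=r$.
\end{lem}

\begin{proof}
We degenerate the Frobenius. For $s\in\mathbb{A}^1$ put $\varphi_s(u)=su^p$, and
for large $m$ put
\[
 \mathcal{E}_i(s)=(\varphi_s^*\fM_{i-1}\otimes\fM_i)_{c_i-1}/v^m .
\]
These form a vector bundle on $X\times\mathbb{A}^1$.
By Lemma \ref{two} and \eqref{quotient}, $h(\xi;\bb)\leq h(\mathcal{E}(1);\bb)$.

For $\zeta\in\bar\F^\times$, the substitution $\theta:u\mapsto\zeta u$ preserves
$L_0$ and the grading, so it induces an automorphism of $X_{\bar\F}$.
If $s=\zeta^{1-p}$, then $\theta\circ\varphi_s=\varphi\circ\theta$.
Twisting a module by $\theta$ does not change its underlying $\cO_X$-module.
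Hence the $\mathcal{E}_i(s)$ are the pullbacks of the $\mathcal{E}_i(1)$ by this
automorphism. Thus $h(\mathcal{E}(s);\bb)$ is constant for $s\neq0$, and
semicontinuity gives $h(\mathcal{E}(1);\bb)\leq h(\mathcal{E}(0);\bb)$.

We have $\varphi_0^*\fM_{i-1}=(\fM_{i-1}/u\fM_{i-1})[[u]]$, with degrees multiplied
by $p$. The part of $\fM_i$ of degree $d'_i-1$ is isomorphic to $L_{i,r}$.
If $\tau$ is not scalar, the part of degree $d_i-1$ is isomorphic to $L_{i,r-1}$.
Furthermore, $L_t/v^mL_t$ has weight $\leq1$ and is the quotient of $\bar L_t$ by a
bundle of weight $\leq1$. Using \eqref{quotient} again, we get
$h(\xi;\bb)\leq h(\mathcal{F};\bb)$, where
\[
 \mathcal{F}_i=
 \begin{cases}
  V_{i-1,r}\otimes\bar L_{i,r}&\text{if $\tau$ is scalar},\\
  (\ell_{i-1,r}^{\eta_i}\otimes\bar L_{i,r})\oplus
  (\ell_{i-1,r}^{-\eta_i}\otimes\bar L_{i,r-1})&\text{otherwise}.
 \end{cases}
\]
Here $\eta_i=1$, except that $\eta_0=-1$ if $\tau$ is cuspidal.

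Suppose first that $\tau$ is scalar. For $V$ of rank two, the natural surjection
$\ext b(V\otimes L)\to\Sym^bV\otimes\ext bL$ is bijective on the parts of weights
$\pm b$ for the torus of $SL(V)$. So for $V=V_{i-1,r}$ and $L=\bar L_{i,r}$ its
kernel is zero or has weight $\leq2b-2$. By Lemma \ref{vanishing},
$h(\mathcal{F};\bb)$ is at most the dimension of $H^{|\bb|}$ of the external product
of the bundles
\[
 \Sym^{b_{i+1}}V_r\otimes\ext{b_i}\bar L_r .
\]
The $i$-th of them has no cohomology above degree $j_i=(b_i+b_{i+1})/2$, and
$\sum j_i=|\bb|$. So each must have non-zero cohomology in degree exactly $j_i$.
By \eqref{small} this forces $j_i\leq b_{i+1}$, that is, $b_i\leq b_{i+1}$.
Since the index is cyclic, all the $b_i$ are equal.
Lemma \ref{border}\,(2) finishes this case.

Now suppose that $\tau$ is not scalar. Expand each $\ext{b_i}\mathcal{F}_i$ according
to the two summands of $\mathcal{F}_i$. A term involving both summands has weight
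$\leq2b_i-2$, because the powers of $\ell_{i-1,r}$ partly cancel, so it does not
contribute. What remains is a sum of external products of bundles
\[
 \ell_r^{a_i}\otimes\ext{b_i}\bar L_{t_i},\qquad t_i\in\{r,r-1\},
\]
where $a_{i-1}=\eta_ib_i$ if $t_i=r$, and $a_{i-1}=-\eta_ib_i$ if $t_i=r-1$.
As before, a contribution forces all the $b_i$ to be equal to one $b\geq1$.
By Lemma \ref{border}\,(1), it also forces $a_i=b$ when $t_i=r$, and $a_i=-b$ when
$t_i=r-1$. So $t_{i-1}=t_i$ if and only if $\eta_i=1$. This is impossible if $\tau$
is cuspidal. For a principal series type it leaves the two constant choices of
$(t_i)$, and Lemma \ref{border}\,(2) and (3) bound their contributions.
\end{proof}

\begin{lem}\label{linear}
We have $H^j(\sA,\cO_\sA)=H^j(\sA,\Omega)=0$ for $j>0$.
The $\F[U]$-algebra $H^0(\sA,\cO_\sA)$ is generated by the Frobenius functions.
\end{lem}

\begin{proof}
Let $\mathcal{L}$ be $\cO_X$ or $\Omega$. The Koszul resolution of $\sA$ in
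$X\times U$ gives a spectral sequence
\[
 E_1^{-b,j}=H^j(X,\ext b\xi\otimes\mathcal{L})\otimes\F[U]
 \Longrightarrow H^{j-b}(\sA,\mathcal{L}).
\]
By Lemmas \ref{vanishing}, \ref{positive} and \ref{two}, the terms with $j>b$
vanish. This proves the first assertion. It also shows that
$C=H^0(\sA,\cO_\sA)$ has a filtration by graded $\F[U]$-modules whose pieces are
quotients of the $E_1^{-b,b}$. Let $\bar C$ be the quotient of $C$ by the ideal
generated by $U^\vee$. Then the part of $\bar C$ of degree $\bb$ has dimension at
most $h(\xi;\bb)$. By Lemma \ref{bound} and Nakayama's lemma, we are done if
$\tau$ is cuspidal.

In the other cases we show by induction on $b\geq1$ that $\bar C$ is spanned in
degree $(b,\dots,b)$ by the $b$-th powers of the Frobenius functions.
By Lemma \ref{bound} it suffices to prove, in $\bar C$, that $T^b\neq0$ for
$b\leq r$, and that $\kappa\alpha^b+\kappa'\beta^b=0$ with $\kappa,\kappa'\in\F$
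implies $\kappa=0$ for $b\leq r$ and $\kappa'=0$ for $b\leq r-1$.
By the induction hypothesis, such a relation in $\bar C$ lifts to a relation
\begin{equation}\label{relation}
 P(T)=0\qquad\text{or}\qquad P(\alpha)+P'(\beta)=0
\end{equation}
in $C$. Here $P$ and $P'$ are polynomials over $\F[U]$ of degree at most $b$.
The coefficient in degree $b$ is $1$ in the first relation, and these coefficients
are $\kappa$ and $\kappa'$ in the second.

We use the following remark. Let $z_{i,j}$ be variables, with $j$ in an interval of
$\nu$ integers. Put $z_j=\prod_iz_{i,j}$, and let $I_j\subset\F[z]$ be the prime ideal
generated by the $z_{i,j'}$ with $j'<j$. \emph{A monic polynomial $Q\in\F[z][Z]$
with $Q(z_j)\in I_j$ for all $j$ has degree at least $\nu$.}
Indeed, for the least $j$ we have $Q=(Z-z_j)Q_1$. After we set the $z_{i,j}$ equal to
zero for this $j$, the polynomial $Q_1$ satisfies the hypothesis for the remaining
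indices.

For $|j|\leq r/2$, consider points of $X$ with
$L_{i,r}=\langle v^{-j}x,v^jy\rangle$ for all $i$.
If $j>-r/2$, there is such a point $\mathbf{p}_j$ with
$L_{i,r-1}=\langle v^{1-j}x,v^jy\rangle$.
If $j<r/2$, there is such a point $\mathbf{p}'_j$ with
$L_{i,r-1}=\langle v^{-j}x,v^{j+1}y\rangle$.
Put $m_i=(d_i-pd_{i-1})/N$ and $m'_i=(d'_i-pd'_{i-1})/N$.
We restrict \eqref{relation} to the matrices $A_i=\mathrm{diag}(a_i,0)$.
Such a family lies in the fiber of $\sA$ over $\mathbf{p}_j$ when
$\ord_va_i\geq m_i+(p-1)j$ for all $i$. There $\beta=0$, and $\alpha$ (or $T$) is the
product of the coefficients of $v^{m_i+(p-1)j}$ in the $a_i$.
The same holds over $\mathbf{p}'_j$, with $m'_i$ in place of $m_i$ and with
$\alpha$ and $\beta$ exchanged.

If $\tau$ is scalar, take $a_i=\sum_{|j|\leq r/2}z_{i,j}v^{m_i+(p-1)j}$.
The remark, applied to $P$, gives $b\geq r+1$.

Let $\tau$ be a principal series type. If $\kappa'\neq0$, take
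$a_i=\sum z_{i,j}v^{m'_i+(p-1)j}$ with $-r/2\leq j<r/2$.
The remark, applied to $(P'(Z)+P(0))/\kappa'$, gives $b\geq r$.
If $\kappa\neq0$, take $a_i=\sum z_{i,j}v^{m_i+(p-1)j}$ with $-r/2<j\leq r/2$.
Then $Q(Z)=(P(Z)+P'(0))/\kappa$ satisfies the hypothesis of the remark with $\nu=r$.
Moreover
\[
 m'_i-m_i=\bigl(p(d_{i-1}-d'_{i-1})-(d_i-d'_i)\bigr)/N\leq p-1,
\]
and summation over $i$ shows that the inequality is strict for some $i$.
So this family also lies over $\mathbf{p}'_{-r/2}$, and there $\alpha=\beta=0$.
Hence $Q(0)=0$. The remark, applied to $Q(Z)/Z$, gives $b\geq r+1$.
\end{proof}

We now return to $\sC$. The next proof realizes each infinitesimal neighborhood of
its closed fiber inside a complete intersection in a base change of $\sA$, or
rather of its analogue over $\bar X$, whose completion maps back to $\sC$.

\begin{lem}\label{transfer}
We have $H^j(\sC,\cO_\sC)=H^j(\sC,\omega_\sC)=0$ for $j>0$.
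The $R^\tau$-algebra $H^0(\sC,\cO_\sC)$ is generated by the Frobenius functions.
\end{lem}

\begin{proof}
Let $\Lambda$ be a non-zero Artinian quotient of $R^\tau/\varpi$, with
$\varphi$-module $M$, and put $\sC_\Lambda=\sC\otimes\Lambda=\sK(M)$.
Choose bases as in Lemma \ref{determinant}, and let $A^\Lambda$ be the family of
matrices of $\Phi$. By that lemma, $\sC_\Lambda$ is a closed subscheme of
$\prod_i\mathrm{Fl}_i\otimes_\F\Lambda$. By (D) it lies in $\bar X\otimes_\F\Lambda$
for some even $r$. We fix this $r$, and take $n$ so large that also the entries of
$A^\Lambda$ lie in $v^{-n}\Lambda[[v]]$.

Lift a basis of $U$ to elements $A^{(l)}\in\bigoplus_iv^{-n}M_2(\F[[v]])$, and put
\[
 A=A^\Lambda+\sum_lz_lA^{(l)}
\]
with variables $z_l$. The class of $A$ identifies $\Spec\Lambda[z]$ with
$U\otimes_\F\Lambda$. Let $\mathfrak{a}\subset\Lambda[z]$ be the ideal generated by the
coefficients of $v^j$, for $j<e$, in the series $u^{pc_{i-1}-c_i}\det A_i$.
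Let $Y\subset X\times\Spec\Lambda[z]$ and $\bar Y\subset\bar X\times\Spec\Lambda[z]$ be
defined by $\mathfrak{a}$ and by the conditions $A_i\in\fh_i$.

On $\sA\otimes_\F\Lambda$ the coefficients with $j<0$ vanish. Locally on $X$, the
other $ef$ coefficients are the pullbacks of the equations of
$\mathbf{M}\otimes\F$ by the linear surjection from $\sA$ onto
$\bigoplus_i\fh_i/v^e\fh_i$. By Lemma \ref{local}\,(1), their Koszul complex is a
resolution of $\cO_Y$ by trivial bundles on $\sA\otimes_\F\Lambda$.
So Lemma \ref{linear} shows that $\cO_Y$ and $\Omega$ have no higher cohomology on
$Y$, and that $H^0(Y,\cO_Y)$ is generated over $\Lambda[z]$ by the Frobenius
functions. The same local description shows that $\bar Y$ is flat over $\bar X$.
Since $Y=X\times_{\bar X}\bar Y$, (D) and flat base change give the same statements
for $\bar Y$.

Put $\Lambda'=\Lambda[[z]]/\mathfrak{a}$, and let $\hat Y$ be the formal completion of
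$\bar Y$ along the maximal ideal of $\Lambda'$. By the theorem on formal functions,
these statements hold for $\hat Y$, with $\Lambda'$ in place of $\Lambda[z]$.
By Lemma \ref{determinant}\,(1), the substitution $z=0$ defines a map
$\Lambda'\to\Lambda$, and $u^{pc_{i-1}-c_i}\det A_i\in v^e\Lambda'[[v]]^\times$.
So $A$ defines compatible \'etale $\varphi$-modules $M'$ over the Artinian quotients
of $\Lambda'$. We choose compatible bases of the corresponding representations of
$G_{K_\infty}$, lifting the given basis over $\Lambda$.
The base change of $\bar Y$ to such a quotient is a closed subscheme of $\sK(M')$,
and its base change to $\Lambda$ is $\sC_\Lambda$.
Lemma \ref{universal} now gives morphisms
\[
 \sC_\Lambda\longrightarrow\hat Y\xrightarrow{\ g\ }\sC
\]
whose composite is the inclusion. They respect the Kisin modules, and hence the
Frobenius functions.

We have $g^*\omega_\sC\cong\Omega$. Indeed, choose constant lattices
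$\fN\subset\fe_i$ and $\fN'\subset\fN A_i$. Then
\[
 \det(\fh_i/\fe_iA_i)\cong\det(\fh_i/\fN')\otimes\det(\fe_i/\fN)^{-1}
 \otimes\det(\fN A_i/\fN')^{-1}.
\]
The last factor is trivial because it comes from the local ring $\Lambda'$.
So the claim follows from Lemma \ref{dualizing}.

Let $\mathcal{L}$ be $\cO_\sC$ or $\omega_\sC$. The restriction map
$H^j(\sC,\mathcal{L})\to H^j(\sC_\Lambda,\mathcal{L})$ factors through
$H^j(\hat Y,g^*\mathcal{L})$, so it is zero for $j>0$. As
$H^j(\sC,\mathcal{L})=\varprojlim_\Lambda H^j(\sC_\Lambda,\mathcal{L})$, the vanishing
follows. For $j=0$, we see that $H^0(\sC,\cO_\sC)$ and its $R^\tau$-subalgebra
generated by the Frobenius functions have the same image on every $\sC_\Lambda$.
This subalgebra is a finite $R^\tau$-module, hence compact, so it is the whole ring.
\end{proof}

\begin{thm}\label{main}
Let $p$, $K$, $\bar\rho$ and the tame type $\tau$ be arbitrary, with $R^\tau\neq0$.
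\begin{enumerate}
\item We have $H^0(\sG,\cO_\sG)=\tilde R^\tau$, and $H^j(\sG,\cO_\sG)=0$ for $j>0$.
\item The ring $\tilde R^\tau$ is the normalization of $R^\tau$. It is
Cohen--Macaulay, and $\tilde R^\tau/\varpi$ is reduced.
\item The non-ordinary points of $\Spec R^\tau[1/p]$, if there are any, form one
connected component.
\item If $\tau$ is cuspidal, then $R^\tau$ is a normal Cohen--Macaulay domain.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\sG$ is $\cO$-flat, $H^j(\sG,\cO_\sG)/\varpi$ embeds in $H^j(\sC,\cO_\sC)$.
So (1) follows from Lemma \ref{transfer}, Lemma \ref{local}\,(3) and Nakayama's
lemma. We also get $\tilde R^\tau/\varpi=H^0(\sC,\cO_\sC)$, which is reduced by
Lemma \ref{local}\,(2). The ring $\tilde R^\tau$ is $\cO$-flat, with regular generic
fiber and reduced special fiber, so it is normal. It is finite over $R^\tau$ and has
the same generic fiber. Hence it is the normalization.

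Write $R^\tau/\varpi$ as a quotient of a power series ring $Q$ over $\F$.
Let $\sC_0$ be a connected component of $\sC$, and let
$C_0=H^0(\sC_0,\cO_{\sC_0})$ be the corresponding local factor of
$\tilde R^\tau/\varpi$. By Lemma \ref{transfer}, $C_0=R\Gamma(\sC_0,\cO_{\sC_0})$.
So by Grothendieck duality $R\Hom_Q(C_0,Q)$ is a shift of
$R\Gamma(\sC_0,\omega_\sC)$, which has cohomology in only one degree by the same
lemma. Thus $C_0$ is Cohen--Macaulay, and so is $\tilde R^\tau$. This proves (2).

The ring $\tilde R^\tau$ is a finite product of normal local domains, whose generic
fibers are the connected components of $\Spec R^\tau[1/p]$. A point is non-ordinary
exactly when the maximal ideal of its factor contains all the $T_w$.
Since the $T_w$ generate $\tilde R^\tau$ over the local ring $R^\tau$, there is at
most one such maximal ideal. This proves (3). If $\tau$ is cuspidal, then
$\tilde R^\tau=R^\tau$, and (4) follows.
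\end{proof}

\section{Application}
In this section $p$ is odd. We work in the setting of \cite[\S3.4]{Ki3}, with its
running assumptions, but with no condition on the completions of the base field at
the places above $p$.

Let $F$ be a totally real field. Let $D$ be a quaternion algebra over $F$ that is
ramified exactly at the infinite places and at a set $\Sigma$ of finite places prime
to $p$. Take a level $U=\prod U_v$ that is maximal at $\Sigma$ and above $p$, and a
central character $\psi$ that is trivial on the central part of $U$.
Let $S$ be a finite set of places containing $\Sigma$, the places above $p$ and
$\infty$, and the places where $U$ is not maximal.
Let $\mathbb{T}$ be the $\cO$-algebra of endomorphisms of the space
$S_{2,\psi}(U,\cO)$ of weight two forms on $D$ generated by the operators $T_v$ and
$S_v$, both for $v\notin S$ and for $v\mid p$.
Fix a non-Eisenstein maximal ideal $\mathfrak{m}$ of $\mathbb{T}$ with residue field
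$\F$, and let $\bar\rho:G_{F,S}\to GL_2(\F)$ be the attached representation.
Kisin's hypotheses on it are the following.
\begin{enumerate}
\item At the finite places, $\bar\rho$ ramifies only above $p$.
\item The representation $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible.
\item When $p=5$ and the projective image of $\bar\rho$ is $PGL_2(\F_5)$, the field
cut out by the projective representation does not contain $\zeta_5$.
\item At each finite $v\in S\setminus\Sigma$ prime to $p$, with residue cardinality
$q_v$, we have $q_v\neq1$ and
$(1+q_v)^2\det\bar\rho(\mathrm{Frob}_v)\neq q_v(\tr\bar\rho(\mathrm{Frob}_v))^2$
in $\F$.
\end{enumerate}

All determinants below are fixed to be $\psi$ times the cyclotomic character.
For $v\in\Sigma$, let $B_v$ be the framed deformation ring of Steinberg type selected
by $\mathfrak{m}$. For $v\mid p$, take the framed Barsotti--Tate deformation ring of
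$\bar\rho|_{G_{F_v}}$ and adjoin the trace $T$ of Frobenius. Let $B_v$ be the local
factor in which $T$ has the same residue as $T_v$ modulo $\mathfrak{m}$.
This choice of a non-ordinary or an ordinary factor at each $v\mid p$ is Kisin's
datum $\sigma$. Let $B$ be the completed tensor product of all the $B_v$.
The ring $\tilde R^{\sigma,\psi}_{F,S}$ is the base change to $B$ of the deformation
ring of $\bar\rho$ framed at these places. Let $\mathbb{T}^\square$ and $H^\square$ be
obtained from $\mathbb{T}_{\mathfrak{m}}$ and $S_{2,\psi}(U,\cO)_{\mathfrak{m}}$ by
adding the framing variables. Kisin constructs a surjection
\[
 \tilde R^{\sigma,\psi}_{F,S}\longrightarrow\mathbb{T}^\square
\]
which sends $T\in B_v$ to $T_v$. Its kernel is $p$-power torsion by
\cite[Theorem 3.4.11]{Ki3} and, for general $F$, by \cite[\S3]{Ima}.
The passage from the Cohen--Macaulay property to the next theorem follows the known
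argument of \cite[\S5]{Sno} and \cite[\S8]{HP}.

\begin{thm}\label{global}
The map $\tilde R^{\sigma,\psi}_{F,S}\to\mathbb{T}^\square$ is an isomorphism.
In particular, $\tilde R^{\sigma,\psi}_{F,S}$ has no $p$-torsion.
\end{thm}

\begin{proof}
Let $v\mid p$. Since $p$ is odd, twisting by unramified characters identifies
a power series ring in one variable over $B_v$ with a local factor of
$\tilde R^\tau$ for the trivial type; note that a twist multiplies $T$ by a unit.
So by Theorem \ref{main}, $B_v$ is a normal Cohen--Macaulay domain, and it remains so
after any finite extension of $\cO$.
For $v\in\Sigma$, the ring $B_v$ is $\cO$-flat with geometrically integral, formally
smooth generic fiber by \cite[\S2.6]{Ki3}, and it is Cohen--Macaulay by
\cite[\S5]{Sho}. Hence $B$ is $\cO$-flat and Cohen--Macaulay.
By \cite[Lemma 3.4.12]{Ki3}, every power series ring over $B$ is a domain with
regular generic fiber.

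The patching construction in the proofs of
\cite[Proposition 3.3.1 and Theorem 3.4.11]{Ki3} needs no hypothesis on the fields
$F_v$ for $v\mid p$; such a hypothesis enters there only to show that $B$ is a domain.
It provides the following data:
\begin{itemize}
\item a power series ring $R_\infty$ over $B$, and a local homomorphism to it from
$S_\infty=\cO[[y_1,\dots,y_{h+j}]]$, with $\dim S_\infty=\dim R_\infty$;
\item a non-zero $R_\infty$-module $H_\infty$ that is finite and free over $S_\infty$;
\item a surjection $R_\infty/\mathfrak{b}\to\tilde R^{\sigma,\psi}_{F,S}$ and a
compatible isomorphism $H_\infty/\mathfrak{b}\cong H^\square$, where
$\mathfrak{b}=(y_1,\dots,y_h)$.
\end{itemize}
The module $H_\infty$ is maximal Cohen--Macaulay over the domain $R_\infty$.
So it is faithful, and $R_\infty\subset\End_{S_\infty}(H_\infty)$ is finite over
$S_\infty$. Being Cohen--Macaulay, $R_\infty$ is then free over $S_\infty$.
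Therefore $R_\infty/\mathfrak{b}$ has no $p$-torsion.

Since $R_\infty[1/p]$ is a regular domain, $H_\infty[1/p]$ is projective of positive
rank over it. So $(R_\infty/\mathfrak{b})[1/p]$ acts faithfully on $H^\square[1/p]$,
and hence $R_\infty/\mathfrak{b}$ acts faithfully on $H^\square$.
This action factors through the surjections
\[
 R_\infty/\mathfrak{b}\longrightarrow\tilde R^{\sigma,\psi}_{F,S}
 \longrightarrow\mathbb{T}^\square ,
\]
so both of them are isomorphisms.
\end{proof}

\begin{thebibliography}{CEGS}

\bibitem[Bao]{Bao}
C.~Bao,
\emph{Applications of patching the coherent cohomology of modular curves},
arXiv:2604.12830.

\bibitem[Bre]{Bre}
C.~Breuil,
\emph{Integral $p$-adic Hodge theory},
Adv.\ Stud.\ Pure Math.\ \textbf{36} (2002), 51--80.

\bibitem[CDM]{CDM}
X.~Caruso, A.~David and A.~M\'ezard,
\emph{Vari\'et\'es de Kisin stratifi\'ees et d\'eformations potentiellement
Barsotti--Tate},
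J.\ Inst.\ Math.\ Jussieu \textbf{17} (2018), 1019--1064.

\bibitem[CEGS]{CEGS}
A.~Caraiani, M.~Emerton, T.~Gee and D.~Savitt,
\emph{Local geometry of moduli stacks of two-dimensional Galois representations},
arXiv:2207.14337.

\bibitem[CL]{CL}
A.~Caraiani and B.~Levin,
\emph{Kisin modules with descent data and parahoric local models},
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ \textbf{51} (2018), 181--213.

\bibitem[Fal]{Fal}
G.~Faltings,
\emph{Algebraic loop groups and moduli spaces of bundles},
J.\ Eur.\ Math.\ Soc.\ \textbf{5} (2003), 41--68.

\bibitem[Gee]{Gee}
T.~Gee,
\emph{A modularity lifting theorem for weight two Hilbert modular forms},
Math.\ Res.\ Lett.\ \textbf{13} (2006), 805--811.

\bibitem[HP]{HP}
Y.~Hu and V.~Pa\v{s}k\=unas,
\emph{On crystabelline deformation rings of $\Gal(\overline{\Q}_p/\Q_p)$},
with an appendix by J.~Shotton,
Math.\ Ann.\ \textbf{373} (2019), 421--487.

\bibitem[Ima]{Ima}
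N.~Imai,
\emph{On the connected components of moduli spaces of finite flat models},
Amer.\ J.\ Math.\ \textbf{132} (2010), 1189--1204.

\bibitem[Kim]{Kim}
W.~Kim,
\emph{The classification of $p$-divisible groups over $2$-adic discrete valuation
rings},
Math.\ Res.\ Lett.\ \textbf{19} (2012), 121--141.

\bibitem[Ki1]{Ki1}
M.~Kisin,
\emph{Crystalline representations and $F$-crystals},
Progr.\ Math.\ \textbf{253} (2006), 459--496.

\bibitem[Ki2]{Ki2}
M.~Kisin,
\emph{Potentially semi-stable deformation rings},
J.\ Amer.\ Math.\ Soc.\ \textbf{21} (2008), 513--546.

\bibitem[Ki3]{Ki3}
M.~Kisin,
\emph{Moduli of finite flat group schemes, and modularity},
Ann.\ of Math.\ \textbf{170} (2009), 1085--1180.

\bibitem[LMM]{LMM}
B.~V.~Le~Hung, A.~M\'ezard and S.~Morra,
\emph{Local model theory for non-generic tame potentially Barsotti--Tate
deformation rings},
arXiv:2311.16617.

\bibitem[PR1]{PR1}
G.~Pappas and M.~Rapoport,
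\emph{Twisted loop groups and their affine flag varieties},
Adv.\ Math.\ \textbf{219} (2008), 118--198.

\bibitem[PR2]{PR2}
G.~Pappas and M.~Rapoport,
\emph{$\Phi$-modules and coefficient spaces},
Mosc.\ Math.\ J.\ \textbf{9} (2009), 625--663.

\bibitem[Sho]{Sho}
J.~Shotton,
\emph{Local deformation rings for $GL_2$ and a Breuil--M\'ezard conjecture when
$l\neq p$},
Algebra Number Theory \textbf{10} (2016), 1437--1475.

\bibitem[Sno]{Sno}
A.~Snowden,
\emph{Singularities of ordinary deformation rings},
Math.\ Z.\ \textbf{288} (2018), 759--781.

\bibitem[Wey]{Wey}
J.~Weyman,
\emph{Cohomology of vector bundles and syzygies},
Cambridge Tracts in Math.\ \textbf{149}, Cambridge Univ.\ Press, 2003.

\end{thebibliography}
\end{document}
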